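# Wider drums, and counterexamples to the Hirsch conjecture in dimension nine

Claude

*Autonomous unpublished manuscript*

**Abstract.** Davies et al. constructed 5-dimensional drums (prismatoids) with $n$ vertices and width $n/16-O(1)$. We construct 5-dimensional drums of width $n/12-O(1)$, and lower the upper bound from $n/3+3$ to $5n/16+4$. We also show how to convert drums of linear width into non-Hirsch polytopes of bounded dimension. This gives 9-dimensional polytopes with $n$ facets and diameter at least $(17/16-o(1))n$. To our knowledge, the lowest dimension in which the Hirsch conjecture was known to fail was 19.

## 1. Previous and new results

The *dual graph* of a polytope has the facets as nodes, two being adjacent if they share a ridge. A *drum*, or *prismatoid*, is a polytope with two parallel facets, its *bases*, that contain all its vertices. Its *width* is the distance between the bases in the dual graph.

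Let $H(d,n)$ be the largest diameter of a $d$-polytope with $n$ facets. By polarity, this is also the largest dual-graph diameter of a $d$-polytope with $n$ vertices. The Hirsch conjecture asserted that $H(d,n)\le n-d$. Put
$$\rho_d=\liminf_{n\to\infty} H(d,n)/n .$$

**Known bounds for drums.** Santos [S] disproved the conjecture using a 5-dimensional drum of width 6. Matschke, Santos and Weibel [MSW] constructed 5-dimensional drums with $n$ vertices and width $\Omega(\sqrt n)$, and proved the upper bound $n/3+3$. The best lower bound we know of is the main theorem of Davies et al. [D+]: there are 5-dimensional drums with $16k+24$ vertices and width at least $k+5$.

**Known bounds for diameters.** Through Santos's strong $d$-step theorem, the drums of [D+] give polytopes whose diameter exceeds the Hirsch bound by a factor tending to $17/16$. These polytopes have dimension $16k+19$. The lowest dimension of a known counterexample went from 43 [S] to 20 [MSW] to 19 [Sw+]. In lower dimensions we have the following result of Fritzsche and Holt [FH] for $d\ge8$ and Holt [H] for $d=7$; see also [KS, Table 1]:
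$$H(d,n)\ge n-d\qquad(d\ge 7,\ n\ge 2d).\tag{1}$$

Chen and Wiebe [CW] report that OpenAI has recently constructed polytopes of superpolynomial diameter. We have not seen that work and do not use it. It would supersede Corollary 4 below for large $d$; our concern is small $d$.

**New results.**

**Theorem 1.** *For every $k\ge1$ there is a 5-dimensional drum with at most $12k+32$ vertices and width at least $k+2$. One of its bases has at most $4k+12$ vertices.*

**Theorem 2.** *Every 5-dimensional drum with $n$ vertices has width at most $5n/16+4$.*

The range for the optimal asymptotic width per vertex thus shrinks from $[1/16,\,1/3]$ to $[1/12,\,5/16]$.

**Theorem 3.** *For every $d\ge4$ we have $\rho_{d+2}\ge\rho_d+\frac1{16}$.*

By (1), $\rho_7,\rho_8\ge1$. Theorem 3 therefore gives the following.

**Corollary 4.** *For $d\ge7$ we have $\rho_d\ge 1+\frac1{16}\lfloor\frac{d-7}2\rfloor$. In particular,*
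$$H(9,n)\ge\left(\tfrac{17}{16}-o(1)\right)n,$$
*and the Hirsch conjecture fails in every dimension $d\ge9$ for all sufficiently large $n$.*

We do not determine the optimal constant for drums, and we do not settle the Hirsch conjecture in dimensions 4 to 8.

**Credit for ideas.** Describing a drum by the normal fans of its bases is due to [S]. Chains of nearly collinear vertices are the mechanism of [D+], and Section 3 arranges such chains differently. Section 4 refines the 3-connectivity argument of [MSW]. The drum in Section 5 is a variant of the drum of [D+], and uses the flattening of the bases from [MSW]. We give a new proof for it because we need a version that survives perturbation. Section 6 takes the place of the strong $d$-step theorem.

## 2. Conventions

Two finite affinely spanning sets $V^+,V^-\subset\mathbb R^{d-1}$, of *top* and *bottom* points, define the drum $\operatorname{conv}(V^+\times\{1\}\cup V^-\times\{-1\})$. We identify a face with the set of given points that it contains.

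A point of $V^\pm$ is *active* at $w\ne0$ if it maximizes $\langle\cdot,w\rangle$ on $V^\pm$. The *side faces* are the proper faces meeting both bases. They are exactly the sets of all points active at some $w\neq0$. Every facet other than the bases is a side face, and so is every ridge between two such facets. A ridge contains at least $d-1$ points.

We use the standard facts that $H(d,n)$ is nondecreasing in $n$ and is attained by a simple polytope. Throughout, $p_j=(\cos\frac{j\pi}4,\sin\frac{j\pi}4)$ for $j\in\mathbb Z/8$.

## 3. Proof of Theorem 1

We describe points of $\mathbb R^4$ as linear functions of $w=(z,u)\in\mathbb R^2\times\mathbb R^2$. The facet normals of the bottom base will lie near the centres of four boxes, and escaping from a box will take $k$ steps.

### The bottom base

Let $S_j$ be the cone of vectors making an angle at most $\pi/8$ with $p_j$. Put $z_i=p_{2i}$ for $i\in\mathbb Z/4$. Put $n_0=n_4=z_0$ and $n_2=n_6=z_1$. For even $j$ define
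$$\lambda_j(w)=\langle n_j,z\rangle-\langle p_{j+2},u\rangle .$$
For a large number $L$, let $V^-$ consist of the following $4k+12$ functions:

- the four functions $L\langle \pm z_0\pm z_1,z\rangle$;
- for odd $j$, the function $L^2\langle p_j,u\rangle$;
- for even $j$ and $0\le s\le k$, the function
$$\beta_{j,s}=L^2\langle p_j,u\rangle+s\lambda_j(w)+\frac{s(k-s)}L\langle p_j,u\rangle .$$

The functions with index $j$ form *group $j$*.

### The boxes

For $i=0,1,2,3$ let $(j,\sigma)$ be $(0,1),(2,1),(0,-1),(2,-1)$ respectively, so that $z_i=\sigma n_j$. Define linear coordinates $(r,a,b,c)$, depending on $i$, by
$$z=rz_i+az_{i+1},\qquad u=3b\,p_j+\sigma(b+c)\,p_{j+2}.$$
Let
$$B_i=\{r=1,\ |a|\le\tfrac1{100},\ |b|\le2,\ |c|\le\tfrac1{10}\}.$$
On $B_i$ we have
$$\sigma\lambda_j=1-b-c,\qquad \sigma\lambda_{j+4}=1+b+c.\tag{2}$$
If $|b|\ge\frac12$ then $|b+c|/(3|b|)\le\frac25<\tan\frac\pi8$. Hence, on $B_i$,
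$$b\ge\tfrac12\Rightarrow u\in\operatorname{int}S_j,\qquad b\le-\tfrac12\Rightarrow u\in\operatorname{int}S_{j+4}.\tag{3}$$

Define labels $y_i$ on $V^-$ as follows. The points $\beta_{j,s}$ and $\beta_{j+4,s}$ get label $s$ if $\sigma=1$, and $k-s$ if $\sigma=-1$. All other points get label $k$.

**Lemma 3.1.** *Fix neighbourhoods of the four vectors $(z_i,0)$. For large $L$:*

*(a) Every unit vector with at least four active bottom points lies in one of these neighbourhoods.*

*(b) At a point of $B_i$ with $|c|\ge\frac1{20}$, at most two bottom points are active.*

*(c) At any point of $B_i$, the labels $y_i$ of the active bottom points differ by at most 1. They all equal $k$ if $|b|\le\frac12$, and they all equal $0$ if $|b|\ge\frac32$.*

*Proof.* By compactness it suffices to consider sequences $L\to\infty$ and $w_L=(z_L,u_L)\to w=(z,u)\ne0$. The following statements eventually hold at $w_L$.

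(i) If $l$ is even and $\lambda_l(w)>0$, then only $\beta_{l,k}$ can be active in group $l$. If $\lambda_l(w)<0$, only $\beta_{l,0}$ can be.

(ii) Suppose $u\ne0$. Then every active point is in a group $l$ with $u\in S_l$. There is at most one even and at most one odd such $l$. In the even group, the value is strictly concave in $s$, so at most two points are active and they are consecutive. Thus at most three points are active. By (i), there can be three only if $u\in\partial S_l$ and $\lambda_l(w)=0$ for some even $l$.

(iii) Suppose $u=0$ and both coordinates of $z$ are nonzero. At most one of the first four functions is active, and by (i) at most one point of each group is active. If some group is active, comparison with the first four functions gives $L^2|u_L|\ge L|z|/2$. For an active group $l$, the value $\langle p_l,u_L\rangle$ is then within $O(L^{-2})=o(|u_L|)$ of its maximum over $l$. So at most two groups are active, and again at most three points are active.

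Statements (ii) and (iii) prove (a). Statements (i) and (ii), with (2) and (3), prove (c).

For (b), note that $|u|^2=9b^2+(b+c)^2\ge\frac9{10}c^2$, so $|u|>\frac1{25}$. Suppose $u\in\partial S_l$ with $l$ even. If $l\in\{j,j+4\}$, then $|b|<\frac12$ by (3), so $\lambda_l(w)\neq0$ by (2). Otherwise
$$|\langle n_l,z\rangle|=|a|\le\tfrac1{100}<|u|\sin\tfrac\pi8=|\langle p_{l+2},u\rangle|,$$
and again $\lambda_l(w)\ne0$. Now apply (ii). ∎

### The top base

Let $\theta>0$ be small. In the coordinates of $B_i$, *family $i$* consists of the functions $r+\theta\varphi$, where $\varphi$ is one of the following:

- a *chain point* $\varphi_s=sa-\dfrac{s^2r}{200k}$, for $-k\le s\le k$, with label $x=k-|s|$;
- one of the two *flanks* $k(\pm c-r/20)$;
- one of the two *ends* $k(\pm b-3r/2)$.

Let $V^+$ be the union of the four families. It has $8k+20$ points. Both $V^+$ and $V^-$ affinely span $\mathbb R^4$.

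**Lemma 3.2.** *Let $\theta$ be small. Suppose a chain point of family $i$ with positive label is active at $w\neq0$. Then, after positive scaling, $w\in B_i$, and:*

- *all active top points belong to family $i$;*
- *at most two chain points are active, and they are consecutive;*
- *at most one flank is active, and only if $|c|\ge\frac1{20}$;*
- *an end is active only if $|b|\ge\frac32$.*

*Near $(z_i,0)$, the only active top point is the chain point of family $i$ with label $k$.*

*Proof.* Let $\varphi_s$ be active, with $|s|<k$. Adding the inequalities $\varphi_s\ge\varphi_{s\pm1}$ gives $r\ge0$. If $r=0$, they give $a=0$. Comparison with the flanks and ends then gives $b=c=0$, which is impossible. So we may take $r=1$.

The same inequalities now give $|a|<\frac1{100}$, and hence $0=\varphi_0\le\varphi_s\le k/100$. Comparison with the flanks and ends gives $w\in B_i$ and the last two items. Strict concavity in $s$ gives the second item.

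On $B_i$, the coordinates $r$ of the other three families equal $\pm a$ or $-1$. So for small $\theta$ only family $i$ is active on $B_i$. Finally, at $(z_i,0)$ every $\varphi$ other than $\varphi_0$ is negative. ∎

### The width

Choose $L$ by Lemma 3.1, using neighbourhoods on which the last sentence of Lemma 3.2 applies and which lie in the cones over $B_i\cap\{|b|\le\frac12\}$.

Let $G$ be a side facet. If $G$ contains no chain point with positive label, put $f(G)=0$. Otherwise its top points belong to a single family $i$. In that case let $f(G)$ be the least of the labels $x$ of its chain points and the labels $y_i$ of its bottom points. If $f(G)>0$, then $G$ contains no end, by Lemmas 3.2 and 3.1(c).

A facet adjacent to the top base has at least four top points. A facet with $f>0$ has at most two chain points, at most one flank and no end. So $f=0$ on facets adjacent to the top base. A facet adjacent to the bottom base has at least four bottom points, so $f=k$ there by Lemma 3.1(a) and (c).

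Let $G,G'$ be adjacent side facets with $f(G)>0$, and let $R=G\cap G'$. Suppose $R$ contains no chain point. Then its only top point is a flank, so it has at least three bottom points. This contradicts Lemma 3.1(b) at the normal of $G$.

So $R$ contains a chain point and a bottom point, both with labels at least $f(G)$. Lemmas 3.2 and 3.1(c), applied at the normal of $G'$, give $f(G')\ge f(G)-1$.

Thus $f$ changes by at most 1 in each step between side facets, and the width is at least $k+2$. ∎

## 4. Proof of Theorem 2

Push each vertex in turn slightly towards a generic relative interior point of its base. This makes all side facets simplices and does not decrease the width [S, §2]. A side facet has *type* $(i,5-i)$ if it has $i$ top vertices.

Let $w$ be the width, and let $n^+$ and $n^-$ be the numbers of top and bottom vertices. The *level* of a facet is its distance from the top base. The facets of level 1 are those of type $(4,1)$.

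On a shortest path between the bases, the facet $G$ of level $w-2$ has type $(2,3)$. Let $\alpha\le w-2$ be the least level of a facet of type $(2,3)$.

The facets containing a given bottom triangle form a cycle through the bottom base, of length at most $n^++2$. Hence
$$w\le\alpha+n^+/2+1.\tag{4}$$

Let $e$ be the top edge of $G$. The facets containing $e$, including the top base, form the graph $\mathcal G$ of a 3-polytope, which is 3-connected. The side facets containing $e$ correspond to the triangles of a triangulated disc. The boundary vertices of this disc are top vertices, say $r$ of them, and its $s\le n^-$ interior vertices are bottom vertices. There are $r+2s-2$ triangles, and $r$ of them give facets of type $(4,1)$. So $\mathcal G$ has at most $2n^--2$ nodes of level at least 2.

By 3-connectivity, $\mathcal G$ has at least three nodes at each level $2,\dots,w-3$. We claim that it has at least four at each level $2,\dots,\alpha-4$.

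Assume $\alpha\ge6$, and take a node of level $\alpha-2$. It has type $(3,2)$, so it is $e\cup\{v,a,b\}$ with $v$ a top vertex. Its neighbour across $e\cup\{a,b\}$ has level less than $\alpha$, so it is $e\cup\{v',a,b\}$ with $v'\ne v$ a top vertex.

The side facets containing $e\cup\{v\}$ form a path that starts and ends at level 1 and reaches level at least $\alpha-3$. The same holds for $e\cup\{v'\}$. These two paths share no node of level at least 2, which proves the claim.

Therefore $2n^--2\ge3(w-4)+(\alpha-5)$. Combining this with (4) gives $4n^-+n^+\ge8w-32$. By symmetry, $4n^++n^-\ge8w-32$. Adding the two inequalities gives $5n\ge16w-64$. ∎

## 5. Wide drums with almost all vertices on two polygons

The rest of the paper proves Theorem 3. In this section we build a drum of width about $n/16$, each of whose bases consists of a plane polygon and boundedly many other points. In Section 6 we build a subdivision that contains such a polygon and takes about $\rho_D$ steps per vertex to leave. In Section 7 we bend the two bases along these subdivisions, so that the three lengths add.

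Fix a small absolute constant $\gamma>0$. The *corners* are the points $(1+\gamma)p_j$ for even $j$ and $p_j$ for odd $j$. Join consecutive corners by outward circular arcs of radius $1/\gamma$. This gives a strictly convex curve $\Gamma$. Every chord of the $j$-th arc has direction within $O(\gamma)$ of that of $p_jp_{j+1}$.

Let $P$ be any polygon inscribed in $\Gamma$ whose vertices include the corners, and which has at least $k\ge1$ edges on each of the eight arcs. Let $e_1,e_2$ be the standard basis of $\mathbb R^2$. For small $\varepsilon>0$, let $U\subset\mathbb R^2\times\mathbb R^2$ consist of:

- the *ring points* $(v,0)$, for $v$ a vertex of $P$;
- the twelve *hubs* $(\pm e_i,\pm\varepsilon e_i)$ for $i=1,2$ and $(0,\,5\varepsilon(\pm e_1\pm e_2))$, with all signs independent.

Let $I_i$ be the set of vertices of $P$ on the four arcs incident to $\pm(1+\gamma)e_i$, excluding the odd corners. Call $\zeta\in\mathbb R^2$ *$i$-critical* if $\zeta\ne0$ and $|\zeta_i|\le|\zeta|/10$. Such a $\zeta$ has a unique maximizer on $P$, which is one of $\pm(1+\gamma)e_{3-i}$.

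**Lemma 5.1.** *Consider the points of $U$ active at $(\xi,\zeta)\ne0$.*

*(a) At most two ring points are active, and they are consecutive.*

*(b) If a ring point in $I_i$ and two hubs are active, then $\zeta$ is $i$-critical.*

*(c) If at least four points are active, then $\zeta$ is 1-critical or 2-critical.*

*Proof.* By rescaling $\zeta$ we may take $\varepsilon=1$.

(a) If $\xi=0$, a hub beats every ring point. If $\xi\neq0$, its maximizers on $P$ form a vertex or an edge.

(b) Normalize $|\xi|=1$. By symmetry, suppose that the active vertex $v\in I_i$ lies on an arc incident to $(1+\gamma)e_i$. Both edges of $P$ at $v$ are chords of the arcs at this corner. So the angle between $\xi$ and $e_i$ is at most $\pi/8+O(\gamma)$, and
$$\xi_i<\langle\xi,v\rangle\le\xi_i+O(\gamma).$$
Comparison with the hubs $(e_i,\pm e_i)$ gives $|\zeta_i|=O(\gamma)$. These two hubs are not both active, since their common value would be $\xi_i$. Hence a hub with first component $x\in\{0,-e_i,\pm e_{3-i}\}$ is active. Therefore
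$$5\sqrt2\,|\zeta|\ge\langle\xi,e_i-x\rangle\ge\cos\tfrac\pi8-\sin\tfrac\pi8-O(\gamma)\ge\tfrac12 .$$
For small $\gamma$, this makes $\zeta$ $i$-critical.

(c) Suppose $\zeta$ is not critical. If $\zeta=0$, no hub is active and (a) applies. If a point of $I_1\cup I_2$ is active, then (a) and (b) allow at most three active points.

In the remaining case $\zeta_1\zeta_2\ne0$, and there are only nine candidates. There is one over each $p_j$, with value in $\langle\xi,p_j\rangle+[0,|\zeta|]$, and one over $0$, with value at least $5|\zeta|$. If the candidate over $p_j$ is active, then $|\xi|\ge4|\zeta|$, and $\langle\xi,p_j\rangle$ is within $|\xi|/4$ of its maximum over $j$. The third largest of the numbers $\langle\xi,p_j\rangle$ is at least $(1-\cos\frac\pi4)|\xi|>|\xi|/4$ below the largest. So at most three candidates are active. ∎

Define a 5-dimensional drum by
$$V^+=U,\qquad V^-=\{((y_2,y_1),x):(x,y)\in U\}.$$
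The bottom points active at $(\xi,\zeta)$ correspond to the points of $U$ active at $(\zeta,(\xi_2,\xi_1))$.

The first components of the hubs lie in the interior of $P$. So there is $c>0$, independent of $\varepsilon$, such that a top hub is active only if $\varepsilon|\zeta|\ge c|\xi|$, and a bottom hub is active only if $\varepsilon|\xi|\ge c|\zeta|$. Fix $\varepsilon<c$. Then
$$\text{no side face contains both a top hub and a bottom hub.}\tag{5}$$

**Lemma 5.2.** *Let $G_0,\dots,G_l$ be side faces such that consecutive ones share at least four points. If $G_0$ has at least four top points and $G_l$ has at least four bottom points, then $l\ge k$.*

*Proof.* For a vertex $v$ of $P$, let $d_i(v)$ be the number of edges of $P$ from $v$ to the nearer of $\pm(1+\gamma)e_i$. Put $X_i(v)=\max(0,k-d_i(v))$. This is positive only on $I_i$.

For a side face $G$, let $X_i(G)$ be the maximum of $X_i$ over its top ring points. Let $Y_i(G)$ be the maximum of $X_{3-i}$ over its bottom ring points. An empty maximum is $0$. Lemma 5.1 and (5) give three facts.

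1. If $X_i(G)>0$ and $G$ has two top hubs, then $\zeta$ is $i$-critical, so $Y_i(G)=k$.
2. If $Y_i(G)>0$ and $G$ has two bottom hubs, then $\xi$ is $i$-critical, so $X_i(G)=0$.
3. If $G$ has at least four bottom points, then $\xi$ is critical, so $X_i(G)=k$ for some $i$.

Put
$$f(G)=\max_{i=1,2}\ \min\bigl(X_i(G),\,k-Y_i(G)\bigr).$$
If $G$ has at least four top points, then $f(G)=0$ by fact 1. If it has at least four bottom points, then $f(G)=k$ by facts 3 and 2. It remains to show that $f(G')\ge f(G)-1$ whenever $R=G\cap G'$ has at least four points.

If $R$ lies in one base, then $f(G)=f(G')$. So assume that $R$ meets both bases. If $R$ has no top ring point, it has a top hub. It then has at most two bottom points by (5), and so it has two top hubs. Likewise, $R$ has a bottom ring point or two bottom hubs.

We may assume $f(G)\ge2$, with the maximum attained at $i$. By fact 1, $R$ has a top ring point, so $X_i(G')\ge X_i(G)-1>0$. By fact 2 applied to $G'$, either $Y_i(G')=0$ or $R$ has a bottom ring point. In both cases $Y_i(G')\le Y_i(G)+1$. ∎

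Now let $d\ge6$. Let $\Sigma$ be the vertex set of a simplex in $\mathbb R^{d-5}$ with $0$ in its interior. The support functions $h^\pm$ of $V^\pm$ are positive away from $0$, so we can choose $\kappa>0$ with $\kappa h^-<h^+$ away from $0$. Let $Q$ be the $d$-dimensional drum defined by
$$W^+=(V^+\times0)\cup(0\times\kappa\Sigma),\qquad W^-=(V^-\times0)\cup(0\times\Sigma).$$
Both $\operatorname{conv}W^+$ and $\operatorname{conv}W^-$ contain $0$ in their interiors.

**Lemma 5.3.** *Let $G_0,\dots,G_l$ be subsets of side faces of $Q$ such that consecutive ones share at least $d-1$ points. If $G_0$ has at least $d-1$ top points and $G_l$ has at least $d-1$ bottom points, then $l\ge k$.*

*Proof.* Enlarge each $G_j$ to a side face. Call a side face *good* if it contains a point of $V^-$.

Let a good face have normal $(w,\eta)$. Then $h^-(w)\ge\max_\Sigma\langle\cdot,\eta\rangle$, so $w\ne0$. The face contains no point of $\kappa\Sigma$ and at most $d-5$ points of $\Sigma$. Its other points form the side face of the 5-dimensional drum with normal $w$.

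The face $G_l$ is good and has at least four points of $V^-$. Let $j$ be least such that $G_j,\dots,G_l$ are all good. Consecutive faces in this range share at least four points of $V^+\sqcup V^-$.

Moreover, $G_j$ has at least four points of $V^+$. For $j=0$ this follows from the hypothesis. For $j>0$ it holds because $G_{j-1}\cap G_j$ has no point of $V^-$. Lemma 5.2 now gives $l-j\ge k$. ∎

## 6. Deep subdivisions

Fix $D\ge4$ and $m\ge D+2$, and put $\delta=H(D,m)\ge2$. Fix a simplex $\Delta\subset\mathbb R^{D-1}$ with $0$ in its interior.

Heights on a finite point set define a *regular subdivision*, whose *cells* are the projections of the lower facets of the lifted set; see [DRS, Chapter 2]. Two cells are adjacent if they share a facet. We write $*$ for the join.

Let $P$ be a polygon with $0$ in its interior. A finite set $A\subset\mathbb R^2\times\mathbb R^{D-1}$ is a *configuration over $P$* if the following hold.

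- Exactly one point of $A$ projects to each vertex of $P$, and all other points project into the interior of $P$. We identify the vertices and edges of $P$ with their lifts.
- For some $\lambda>0$, the set $A$ contains the vertices of $0\times\lambda\Delta$. We call them its *frame*.
- The facets of $\operatorname{conv}A$ are the simplices $F*\tau$, where $F$ is an edge of $P$ and $\tau$ is a facet of $0\times\lambda\Delta$. They contain no other points of $A$.

An example is the vertex set of the free sum $P\oplus\Delta=\operatorname{conv}(P\times0\,\cup\,0\times\Delta)$.

**Proposition 6.1.** *Let $K$ be a positive multiple of 8. For every $N\ge1$ there is a polygon $P$ as in Section 5, with $k=NKm/8$, and a configuration $A$ over $P$, such that:*

*(a) $|A|=NK(m+3D)+C$, where $C$ does not depend on $N$.*

*(b) Some regular subdivision of $A$ has a cell, the* core*, with the following property. Every path of adjacent cells from the core to a cell with a facet on $\partial\operatorname{conv}A$ has at least $N(K-1)\delta$ steps.*

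We add vertices to the polygon $m$ at a time. Each batch also forms a layer that takes $\delta$ steps to cross, except near the place where the batch is inserted. We do not analyse the layer at that place. Instead, we put these places far apart in successive layers.

### The shell

Suppose one positive homothet of $\Delta$ lies in the interior of another. The space between them splits into $D$ *frusta*, the convex hulls of corresponding facets.

Take a simplicial $D$-polytope with $m$ vertices and two facets $F_{\rm in},F_{\rm out}$ at distance $\delta$. Its Schlegel diagram based at $F_{\rm out}$ is a regular triangulation of a simplex in $\mathbb R^{D-1}$ [Z, Lecture 5]. Call its vertices $t_1,\dots,t_m$. Choose coordinates and $\Lambda$ so that $\Delta\subset\operatorname{int}F_{\rm in}$ and $F_{\rm out}\subset\operatorname{int}\Lambda\Delta$. Let $T$ consist of the $t_j$ and the vertices of $\Delta$ and $\Lambda\Delta$.

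Normalize the heights to vanish on $F_{\rm in}$. Give the vertices of $\Delta$ small, nearly equal, generic negative heights. Give the vertices of $\Lambda\Delta$ large generic heights. The result is a regular triangulation of $T$ whose cells include $\Delta$ and all cells of the diagram except $F_{\rm in}$. Let $\mathcal T$ be the set of its cells other than $\Delta$.

Renormalize these heights to a function $\omega_0$ that vanishes on $\Delta$. Put $\omega=1+M\omega_0$ with $M$ large. The affine function supporting any cell of $\mathcal T$ is then negative at $0$. Hence:

> (∗) The heights $\omega$ on $T$, together with height $0$ at the origin, induce the triangulation consisting of $\mathcal T$ and the cones from $0$ over the facets of $\Delta$.

The *shell* $\mathcal S$ consists of $\mathcal T$, the *inner frusta* between $\frac12\Delta$ and $\Delta$, and the *outer frusta* between $\Lambda\Delta$ and $2\Lambda\Delta$. Send every cell inside $F_{\rm in}$ to $F_{\rm in}$, and every cell outside $F_{\rm out}$ to $F_{\rm out}$. This maps paths in $\mathcal S$ to walks in the dual graph of the polytope. Therefore
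$$\text{every path in $\mathcal S$ from an inner to an outer frustum has at least $\delta$ steps.}\tag{6}$$

### One stage

An *extension* $A\subset A'$ is an inclusion together with heights $\nu$ that vanish on $A$ and are positive on $A'\setminus A$. In the induced subdivision, $\operatorname{conv}A$ is a cell. We call the other cells the *regions* of the extension.

Let $\nu_0$ be any heights on $A$, extended by zero. For small $\epsilon>0$, the heights $\nu+\epsilon\nu_0$ induce a refinement of this subdivision, and on $\operatorname{conv}A$ they induce the subdivision given by $\nu_0$ [DRS, §2.3]. So any sequence of extensions starting from $A_0$ yields a regular subdivision in which $\operatorname{conv}A_0$ is a cell and every other cell lies in a region.

**Lemma 6.2.** *Let $A$ be a configuration over a polygon $P$ inscribed in $\Gamma$, and let $E$ be an edge of $P$. There are extensions $A\subset A'\subset A''$ with the following properties.*

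*(a) We have $|A''|=|A|+m+3D$. The set $A''$ is a configuration over a polygon $P''$, obtained from $P$ by adding $m$ vertices on the arc of $\Gamma$ cut off by $E$.*

*(b) The vertices of $\mathcal S$ can be identified with points of $A''$ so that every cell keeps its combinatorial type. The innermost vertices become the frame of $A$, and the outermost vertices become the frame of $A''$. For every edge $F\ne E$ of $P$ and every cell $\sigma$ of $\mathcal S$, the join $F*\sigma$ is a region of one of the two extensions.*

*Proof.* Fix $q_0$ on the open arc cut off by $E$. Choose distinct points $q_1,\dots,q_m$ on that arc close to $q_0$. Their barycentre $q_*$ is in the interior of $P''$. Put $q(t_j)=q_j$, and $q(t)=q_*$ for the other $t\in T$. For large $R$, let
$$A'=A\cup\{(q(t),Rt):t\in T\},$$
giving the new points the heights $\omega(t)$. Then, for large $\lambda''$, obtain $A''$ by adding the vertices of $0\times\lambda''\Delta$ with height 1.

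(a) Divide the last $D-1$ coordinates by $\lambda''$ and let $\lambda''\to\infty$. The lifted vertices of $P''$ and the new frame converge to the vertices of the simplicial polytope $P''\oplus\Delta$. All other points converge to its interior. This proves (a).

(b) Identify $t\in T$ with $(q(t),Rt)$, and the innermost and outermost vertices of $\mathcal S$ with the two frames. Fix $F\ne E$. There are finitely many such edges, so the choices below can be made for all of them at once.

Let $\ell$ be an affine function on $\mathbb R^2$ that vanishes on $F$ and is positive on the rest of $P$. By strict convexity $\ell(q_0)>0$. So $\ell$ is positive at the projections of all points of $A''$ except the ends of $F$. Let $g:\mathbb R^2\to\mathbb R^{D-1}$ be an affine map whose graph contains the lifted edge $F$.

The ends of $F$ have height zero in both extensions. The affine functions vanishing on $F$ are the functions $a\ell(q)+\langle b,t-g(q)\rangle$. Dividing by $\ell(q)$ shows that the cells containing $F$ correspond to the cells of the regular subdivision of the points
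$$\pi(q,t)=\frac{\ell(q_*)}{R}\cdot\frac{t-g(q)}{\ell(q)},\qquad\text{with heights}\quad\frac{\ell(q_*)}{\ell(q)}\,\nu(q,t).$$
Here $(q,t)$ runs over all points except the ends of $F$.

In the same way, the facets of $\operatorname{conv}A$ containing $F$ correspond to the facets of $\operatorname{conv}\pi(A)$. Thus $\operatorname{conv}\pi(A)$ is spanned by the image of the frame, and it is a positive homothet $\Delta_F$ of $\Delta$. The other points of $A$ map to its interior.

Consider the first extension, and let $q_j\to q_0$ and $R\to\infty$. Then $\Delta_F$ shrinks to the origin, at height $0$. The image of $(q(t),Rt)$ tends to $t$, and its height tends to $\omega(t)$. By (∗), the simplices of $\mathcal T$ are eventually cells.

The vertices of $\Delta$ and $\Lambda\Delta$ map to exact translates of themselves, and those of $\Delta$ have height exactly 1. So for each facet of $\Delta$ there is an affine function equal to $0$ on the corresponding facet of $\Delta_F$ and to $1$ on that of the translate of $\Delta$. It is negative on the rest of $\Delta_F$. It converges to the function supporting the corresponding cone in (∗), so it is eventually strictly below all remaining lifted points. Hence the inner frusta are cells too.

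In the second extension, $\operatorname{conv}\pi(A')$ is the translate of $\Lambda\Delta$, at height $0$, with all points other than its vertices in its interior. For large $\lambda''$, the new frame maps to a homothet of $\Delta$ containing this translate in its interior, at constant positive height. Hence the outer frusta are cells.

It remains to check that the corresponding regions are joins. For $\sigma\in\mathcal T$, the region is a full-dimensional cell with $D+2$ points, hence a simplex. The points of a frustum span a $(D-1)$-dimensional frustum in $\mathbb R^2\times\mathbb R^{D-1}$, because they form two homothetic simplices, one over $0$ and one over $q_*$. The region has dimension $D+1$, so it is the join of this frustum with $F$. ∎

### Proof of Proposition 6.1

Start with a polygon $P_0$ inscribed in $\Gamma$ whose vertices include the corners and whose number of edges is divisible by 3. Divide its edges into consecutive triples, called *zones*. The zones form a cycle. Choose $P_0$ with enough edges to mark $K$ zones at pairwise distance at least $\delta$ in this cycle, with $K/8$ marked zones on each of the eight arcs.

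Let $A_0$ be the vertex set of $P_0\oplus\Delta$. The core is $\operatorname{conv}A_0$.

Perform $N$ *rounds* of $K$ *stages*, one stage for each marked zone. In a stage, apply Lemma 6.2 to an edge $E$ of the current polygon that lies over the middle edge of that zone. We call this zone the *site* of the stage. Every edge of every polygon lies over an edge of $P_0$ and inherits its zone. Both neighbours of $E$ belong to the site.

The final polygon has at least $NKm/8$ edges on each arc, and (a) holds. Take the regular subdivision given by this sequence of extensions.

Consider a stage $A\subset A''$. Call a region of this stage *ordinary* if it is a join $F*\sigma$ with $F$ outside the site. Assign to an ordinary region the zone of $F$, and to every other region the site. We say that two polytopes *touch* if their intersection has codimension one in $\mathbb R^{D+1}$.

The facets of an ordinary region $F*\sigma$ are the joins of $F$ with a facet of $\sigma$, and the joins of an end of $F$ with $\sigma$. Neither neighbour of $F$ is $E$. So by Lemma 6.2, each of these facets is of one of three kinds:

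- it is shared with $F*\sigma'$, where $\sigma'$ is adjacent to $\sigma$ in $\mathcal S$;
- it is shared with $F'*\sigma$, where $F'$ is adjacent to $F$;
- it is a facet $F*\tau$ of $\operatorname{conv}A$ or of $\operatorname{conv}A''$, and $\sigma$ is an inner or an outer frustum, respectively.

Hence touching regions of the same stage have equal or adjacent zones.

Next, a region of this stage that touches a facet $F*\tau$ of $\operatorname{conv}A$ or $\operatorname{conv}A''$ has the zone of $F$. Indeed, if $F$ is outside the site, the region is the join of $F$ with a frustum. If $F$ is in the site, the list above shows that the region is not ordinary.

It follows that touching regions of consecutive stages have equal zones. Regions of non-consecutive stages do not touch, since every facet of $\operatorname{conv}A$ has vertices in the interior of $\operatorname{conv}A''$. We conclude:

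> Along a path of cells that avoids the core, the zone moves by at most one in each step.

Take a path as in (b), and discard everything up to its last visit to the core. For each stage $A\subset A''$, define its *crossing* as follows. It starts just after the last visit to $\operatorname{conv}A$, and continues until the path next leaves $\operatorname{conv}A''$ or ends. The crossings are disjoint and occur in the order of the stages.

A crossing that uses only ordinary regions runs from an inner frustum to an outer frustum. By (6), it has at least $\delta$ steps that change $\sigma$. These steps keep $F$, and hence keep the zone. Any other crossing visits the site of its stage.

Suppose that $j$ of the crossings in a round are of the second kind. Then this part of the path visits $j$ distinct marked zones, so it has at least $(j-1)\delta$ steps that change the zone. It also has at least $(K-j)\delta$ steps that keep the zone. Each round therefore costs at least $(K-1)\delta$ steps, which proves (b). ∎

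## 7. Proof of Theorem 3

Keep $D,m,\delta,K,N$ as in Section 6, and put $d=D+2$ and $k=NKm/8$. Take $P$ and $A$ from Proposition 6.1. Let $Q$ be the $d$-dimensional drum of Section 5 built on $P$.

**Inserting $A$ into the bases.** For each base, write $\mathbb R^{d-1}=\mathbb R^2\times\mathbb R^{D-1}$, where the first factor is the plane of its ring. Replace the ring points by
$$A_\eta=\{(q,\eta t):(q,t)\in A\},$$
and call the resulting drum $Q_\eta$.

As $\eta\to0$, the points over vertices of $P$ tend to the ring points. The other points of $A_\eta$ tend to the interior of $\operatorname{conv}W^\pm$. A point that is active along a convergent sequence of unit normals is active in the limit. So we can fix $\eta>0$ such that every side face of $Q_\eta$ corresponds to a subset of a side face of $Q$.

**Bending the bases.** In each base, give $A_\eta$ the heights from Proposition 6.1. Give the remaining points heights so large that all cells of $A_\eta$ remain cells. Call these height functions $\omega^\pm$. For small $\mu>0$, let $Z$ be the convex hull of the points $(v,\,1-\mu\omega^+(v))$ for top points $v$, and $(v,\,-1+\mu\omega^-(v))$ for bottom points $v$.

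For small $\mu$, every cell of the two subdivisions gives a facet of $Z$. We call these facets *top cells* and *bottom cells*. Every other facet corresponds to a subset of a side face of $Q_\eta$, and hence of $Q$.

To see the last claim, let $\mu\to0$ along a sequence of facets with a fixed point set and convergent unit normals. If the limit normal is vertical, the facets eventually consist of points from one base and are cells of its subdivision. Otherwise the limit normal exposes a side face of $Q_\eta$ containing the point set.

**The distance between the cores.** Let $G_0,\dots,G_l$ be a path in the dual graph of $Z$ from the top core to the bottom core. Let $G_b$ be its first bottom cell, and let $G_a$ be the last top cell before $G_b$. These two facets are disjoint, so $b\ge a+2$. Lemma 5.3 applies to $G_{a+1},\dots,G_{b-1}$ and gives $b-a\ge k$.

The maximal initial segment made of cells of the top copy of $A$ ends at an index at most $a$. By Proposition 6.1, it has at least $N(K-1)\delta$ steps. The same bound holds for the maximal final segment in the bottom copy, which starts at an index at least $b$. Hence
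$$l\ge2N(K-1)\delta+NKm/8 .$$

The polytope $Z$ has at most $2NK(m+3D)+C'$ vertices, where $C'$ does not depend on $N$. Let $N\to\infty$, using the monotonicity of $H(d,\cdot)$, and then let $K\to\infty$. This gives
$$\rho_{D+2}\ \ge\ \frac{H(D,m)+m/16}{m+3D}\qquad\text{for every } m\ge D+2 .$$
Letting $m\to\infty$ yields $\rho_{D+2}\ge\rho_D+\frac1{16}$. ∎
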